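\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}

\begin{document}

\title[Random Cayley graphs of the symmetric group]{Almost linear diameter of random Cayley graphs of the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cayley graph generated by two independent uniform permutations of $n$ points. We prove that, for every $\varepsilon>0$, its diameter is at most $n(\log n)^{2+\varepsilon}$ with high probability. A counting argument gives a lower bound of order $n\log n$, so the diameter is $n^{1+o(1)}$. This improves the bound $n^2(\log n)^{O(1)}$ of Helfgott, Seress and Zuk. The proof views the two permutations as a random sparse digraph and runs coupled walks on many copies of it, each altered by switching two edges. An annealed estimate shows that one word can make almost all of these walks coalesce. Since the copies have the same law, it follows that short words approximate every permutation of every set of at most $n/(\log n)^{2+o(1)}$ points.
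\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Dixon \cite{Dix69}, two uniform permutations of $n$ points generate the alternating group $A_n$ or the symmetric group $S_n$ with probability tending to one. A basic quantitative question is how long a product of the two permutations and their inverses must be in order to reach an arbitrary element. This length is the \emph{diameter} of the Cayley graph, and counting words shows that it is at least of order $n\log n$. Carefully chosen generating sets of bounded size attain this order \cite{BKL89}, and some even give expanders \cite{Kas07}. If random generators also give expanders, which is a well-known open question, then their diameter has order $n\log n$ too.

The upper bounds for random generators have stayed far from this prediction. Babai and Hetyei \cite{BH92} obtained $n^{O(\log n)}$. Babai and Hayes \cite{BH05}, building on \cite{BBS04}, proved the first polynomial bound, $n^{7+o(1)}$. Schlage-Puchta \cite{SP12} reduced it to $O(n^3\log n)$, and Helfgott, Seress and Zuk \cite{HSZ15} to $n^2(\log n)^{O(1)}$. This left the exponent of the diameter undetermined between $1$ and $2$.

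The exponent $2$ has a simple origin. One builds a $3$-cycle with about $n$ letters, moves it to any position by a short conjugation, and multiplies about $n$ such conjugates. To do better, one has to place many points with a single conjugation, and this requires control of the action on $k$-tuples for large $k$. That action has a spectral gap for fixed $k$ \cite{FJRST98,CGTV24} and, by a theorem of Cassidy \cite{Cas24}, for $k$ up to a small power of $n$. An almost linear diameter calls for $k=n^{1-o(1)}$.

One of our estimates uses annealed walks, as in the work of Capannoli \cite{Cap24} on discordant edges in the voter model on random sparse digraphs. There the expected discordance is reduced to a question about two walks, and their history is split in two. At first they can interact because one follows the path of the other. Once they separate, an annealed exploration shows that they do not interact again before mixing, and later encounters occur at a rate of order $1/n$. A similar decomposition arises here for two walks that read the same word in two digraphs differing by one switch of edges. Such walks can meet or separate only at the switch.

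\subsection*{Our contribution}
We show that the exponent of the diameter is $1$: with high probability the diameter is at most $n(\log n)^{2+o(1)}$. This is within a factor $(\log n)^{1+o(1)}$ of the lower bound. We do not obtain the exact order, nor expansion.

The new step is a comparison between identically distributed digraphs. We place $k$ walks on each of $m$ switched copies of one digraph, and steer them so that almost all the walks with the same index end at the same vertex. There are at most $n^k$ final positions, while the number of initial positions grows exponentially with $km$. Hence, in most copies, a large set of $k$-tuples is sent close to one tuple. Every copy is a uniform pair of permutations, so the conclusion holds for a typical pair. This gives an approximate form of $k$-transitivity for $k$ up to order $n/\log^2 n$, using expansion only on triples.

The remaining steps adapt known ideas. As in \cite{BH05,SP12,HSZ15}, we obtain an element of small support as a power of a permutation with a long cycle, and the use of characters to find one follows \cite{SP12}. Shrinking supports by commutators with random conjugates is taken from \cite{BBS04,HSZ15}. The final correction of errors scale by scale is in the spirit of the Solovay--Kitaev algorithm \cite{DN06}.

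\subsection*{Outline}
Section \ref{sec:models} defines the model and states the results. Section \ref{sec:prelim} collects the mixing estimate, the annealed estimate for switches, and two facts about permutations. Section \ref{sec:proof} proves approximate transitivity and then deduces the bound on the diameter.

\section{Models and results}\label{sec:models}

We first fix the notation for words and Cayley graphs, then describe the random digraph on which the walks move, and finally state the results.

\subsection{Words and Cayley graphs}
Permutations act on $[n]=\{1,\dots,n\}$ from the right, and on tuples coordinate by coordinate. Thus $x\cdot gh=(x\cdot g)\cdot h$. The support $\supp g$ is the set of points moved by $g$. The Hamming distance
\[
d(g,h)=|\{x: x\cdot g\neq x\cdot h\}|=|\supp(gh^{-1})|
\]
is invariant under multiplication on either side. In particular,
\begin{equation}\label{eq:errors}
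d(g_1\cdots g_r,\,h_1\cdots h_r)\le \sum_{i\le r}d(g_i,h_i)\,.
\end{equation}
For two tuples of equal length, $d$ denotes the number of coordinates in which they differ.

Let $G=(\sigma,\tau)\in S_n\times S_n$. For a word $w$ in the letters $\la^{\pm1},\lb^{\pm1}$, let $w(G)$ be the permutation obtained by substituting $\sigma$ for $\la$ and $\tau$ for $\lb$. For $g\in\langle\sigma,\tau\rangle$, let $|g|$ be the least length of a word with $w(G)=g$. The diameter of the Cayley graph is
\[
\diam(G)=\max\{|g| : g\in\langle\sigma,\tau\rangle\}\,.
\]

\subsection{The random digraph}
We identify $G$ with the digraph on $[n]$ that has, for every $x$, an edge $x\to x\cdot\sigma$ of colour $\la$ and an edge $x\to x\cdot\tau$ of colour $\lb$. Under the law $\P$, the permutations $\sigma$ and $\tau$ are independent and uniform. Equivalently, $G$ is a directed configuration model with one out-stub and one in-stub of each colour at every vertex, matched uniformly within colours.

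An event holds \emph{with high probability (w.h.p.)} if its probability tends to $1$ as $n\to\infty$. We write $\bP$ and $\bE$ for auxiliary randomness when the digraph is fixed. Logarithms are natural, and $n$ is assumed large throughout.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $G=(\sigma,\tau)$ be a pair of independent uniform elements of $S_n$, and fix $\varepsilon>0$. With high probability, $\langle\sigma,\tau\rangle\supseteq A_n$ and
\[
\diam(G)\le n(\log n)^{2+\varepsilon}\,.
\]
\end{theorem}

\begin{remark}
There are fewer than $2\cdot 3^D$ reduced words of length at most $D$. Hence $\diam(G)\ge(1-o(1))\,n\log n/\log 3$ whenever $\langle\sigma,\tau\rangle\supseteq A_n$, and Theorem \ref{thm:main} gives
\[
\frac{\log\diam(G)}{\log n}\overset{\P}{\longrightarrow}1\,.
\]
\end{remark}

The main ingredient is the next theorem. Given a constant $c_0>0$, call a pair $(k,\eta)$ \emph{admissible} if $k$ and $1/\eta$ belong to $\{1,2,4,8,\dots\}$ and
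\begin{equation}\label{eq:admissible}
\eta\ge n^{-1/20}\,,\qquad k\le c_0\,\eta^3\,\frac{n}{\log^2 n}\,.
\end{equation}

\begin{theorem}[Approximate transitivity]\label{thm:approx}
There are absolute constants $c_0,C_0>0$ such that w.h.p.\ the following holds. For every admissible $(k,\eta)$, every $Y\subseteq[n]$ with $|Y|=k$ and every $f\in\Sym(Y)$, there is a word $w$ of length at most $C_0\,\eta^{-2}k\log^2n\le n$ with
\[
|\{y\in Y: y\cdot w(G)\neq y\cdot f\}|<\eta k\,.
\]
\end{theorem}

To write a permutation as a word, we approximate it repeatedly and follow the support of the remainder. There are three regimes.
\begin{enumerate}
\item \textit{Large supports.} Down to size $n/(\log n)^{2+o(1)}$, each step halves the support. Together these steps use $(\log n)^{2+o(1)}$ conjugates of one element of length $n(\log n)^{o(1)}$.
\item \textit{Intermediate supports.} As the support shrinks, \eqref{eq:admissible} allows a smaller $\eta$. The support then falls below $n^{1/30+o(1)}$ in $O(\log\log n)$ steps.
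\item \textit{Small supports.} Here we can take $\eta k<1$, so the approximation is exact and one more step finishes.
\end{enumerate}

\begin{remark}[Variants and consequences]
Theorem \ref{thm:main} extends to any fixed number $r\ge2$ of independent uniform generators of $S_n$, since the first two already produce $A_n$. It extends to uniform generators of $A_n$ by conditioning on an event of probability $2^{-r}$. Moreover, simple random walk on a $4$-regular Cayley graph of diameter $D$ has second largest eigenvalue at most $1-1/(4D^2)$, see \cite{DSC93}. So for a random pair the spectral gap is w.h.p.\ at least $n^{-2}(\log n)^{-4-o(1)}$.
\end{remark}

For comparison, we state the best earlier bound on the diameter that we know of.

\begin{theorem}[\cite{HSZ15}]
There is an absolute constant $c$ such that, for a pair $G$ of independent uniform elements of $S_n$, w.h.p.\ $\diam(G)=O(n^2(\log n)^c)$.
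\end{theorem}

The proof in \cite{HSZ15} constructs the words. Ours relies on a counting argument and does not give an efficient way to find them.

\section{Preliminaries}\label{sec:prelim}

\subsection{Random walks on the digraph}
We use the following expansion theorem.

\begin{theorem}[\cite{FJRST98}; see also \cite{CGTV24}]\label{thm:gap}
There is a constant $\kappa>0$ such that w.h.p.\ the operator $\frac14(\sigma+\sigma^{-1}+\tau+\tau^{-1})$, acting on functions of ordered triples of distinct points, has second largest eigenvalue at most $1-\kappa$.
\end{theorem}

A \emph{lazy word} of length $t$ consists of $t$ independent uniform letters from $\{\mathsf 1,\la,\lb\}$, where $\mathsf 1$ acts as the identity. Reading it from a vertex gives a lazy random walk along the out-edges of $G$. Let $P$ be the transition matrix of this walk on $[n]$, and put
\[
T=\lceil 18\kappa^{-1}\log n\rceil\,.
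\]
We call $G$ \emph{mixing} if, for a lazy word $U$ of length $T$, all $r\in\{1,2,3\}$ and all $r$-tuples $\mathbf x,\mathbf y$ of distinct points,
\begin{equation}\label{eq:mixing}
\big|\,n(n-1)\cdots(n-r+1)\,\bP(\mathbf x\cdot U(G)=\mathbf y)-1\,\big|\le \frac1n\,.
\end{equation}

\begin{lemma}\label{lem:mixing}
With high probability $G$ is mixing.
\end{lemma}

\begin{proof}
Assume the conclusion of Theorem \ref{thm:gap}, and let $\phi$ be a real unit vector on triples that is orthogonal to the constants. Then $\|\phi-\sigma\phi\|^2+\|\phi-\tau\phi\|^2\ge4\kappa$, so
\[
\Big\|\frac{\phi+\sigma\phi+\tau\phi}{3}\Big\|^2
=1-\frac{\|\phi-\sigma\phi\|^2+\|\phi-\tau\phi\|^2+\|\sigma\phi-\tau\phi\|^2}{9}\le1-\frac{4\kappa}9\,.
\]
Thus $T$ steps contract such vectors by a factor of at most $e^{-2\kappa T/9}\le n^{-4}$. This gives \eqref{eq:mixing} for $r=3$. The other two cases follow by summing over coordinates.
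\end{proof}

\subsection{Switches and annealed random walks}
Let $J=\lceil n^{1/8}\rceil$. Independently of $G$ and of each other, choose $J$ uniform ordered pairs $(u_j,v_j)$ of distinct points, called \emph{switches}. Define
\[
G_j=\big(\sigma,\,(u_j\,v_j)\tau\big)\,,\qquad j\in[J]\,.
\]
In words, $G_j$ is obtained from $G$ by exchanging the endpoints of the $\lb$-edges that leave $u_j$ and $v_j$. Each $G_j$ has the same law as $G$. We continue to write $\P$ for the joint law of $G$ and the switches.

Let $Q=\{u_j,v_j:j\in[J]\}$. We call the switches \emph{separated} if $|Q|=2J$ and
\begin{equation}\label{eq:separated}
\sum_{c,c'\in Q}\ \sum_{t=0}^{T}P^t(c\cdot\tau,\,c')\le n^{-1/2}\,.
\end{equation}
So a walk that has just crossed a switch is unlikely to reach any switch before it has mixed.

\begin{lemma}\label{lem:separated}
With high probability the switches are separated.
\end{lemma}

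\begin{proof}
We have $\P(|Q|<2J)=O(J^2/n)=o(1)$. To bound the expectation of the sum in \eqref{eq:separated}, let $c,c'$ range over the $2J$ random variables $u_j,v_j$. If they are two different variables, then given $G$ and $c$, the variable $c'$ takes each value with probability at most $1/(n-1)$. Hence $\E[P^t(c\cdot\tau,c')]\le1/(n-1)$.

If they are the same variable, we use the annealed walk. Fix $c$ and the lazy word of length $t\le T$, delete its idle letters and put $\lb$ in front. This gives a nonempty word in $\la,\lb$ of length at most $T+1$. Read it from $c$, revealing each edge of $G$ when it is first used. Until the walk revisits a vertex, each step uses an unrevealed edge, whose endpoint is uniform among at least $n-T$ vertices. At most $T+1$ vertices have been visited. So the walk revisits a vertex with probability at most $(T+1)^2/(n-T)$, and this bounds $\E[P^t(c\cdot\tau,c)]$.

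The expectation of the sum is therefore at most $4J^2(T+1)^3/(n-T)=n^{-3/4+o(1)}$. Markov's inequality completes the proof.
\end{proof}

\subsection{Concentration and characters}
The first fact is a form of Maurey's inequality \cite{Mau79}.

\begin{lemma}\label{lem:concentration}
Let $\mu$ be the uniform measure on the $k!$ orderings of a set of size $k$, and let $r>0$. Suppose that $A,B$ are sets of orderings with $\mu(A)=\mu(B)$ and $d(\mathbf y,\mathbf y')\ge r$ for all $\mathbf y\in A$ and $\mathbf y'\in B$. Then
\[
\mu(A)\le\min\big\{\tfrac12,\ e^{-r^2/(32k)}\big\}\,.
\]
\end{lemma}

\begin{proof}
The sets are disjoint, so $\mu(A)\le1/2$. Assume $A\ne\emptyset$, let $F$ be the distance to $A$, and let $\bar F$ be its mean. Exchanging two entries changes $F$ by at most $2$. So the martingale obtained by revealing the entries one at a time has increments bounded by $2$. By Azuma's inequality, each of the sets $\{F\le\bar F-r/2\}$ and $\{F\ge\bar F+r/2\}$ has measure at most $e^{-r^2/(32k)}$. If $\bar F\ge r/2$, the first contains $A$. Otherwise the second contains $B$.
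\end{proof}

The second fact is a special case of the character bounds of Larsen and Shalev.

\begin{theorem}[\cite{LS08}]\label{thm:characters}
If $h\in S_n$ has $n^{o(1)}$ fixed points, then $|\chi(h)|\le\chi(1)^{1/2+o(1)}$, uniformly over the irreducible characters $\chi$ of $S_n$.
\end{theorem}

Apart from the trivial and sign characters, every irreducible character has degree at least $n-1$. For all these characters and large $n$, we therefore have
\begin{equation}\label{eq:ratio}
\frac{|\chi(h)|}{\chi(1)}\le n^{-1/3}\qquad\text{if $h$ has at most $\log^2n$ fixed points.}
\end{equation}

\section{Proof of the main result}\label{sec:proof}

In the first subsection we prove Theorem \ref{thm:approx}. In the second we construct short elements with supports of many different sizes, and use them to turn approximations into exact words.

\subsection{Approximate words}
We begin by making walks on different switched copies coalesce.

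\begin{lemma}[Few discordant walks]\label{lem:coalescence}
Suppose that $G$ is mixing and the switches are separated. Let $I\subseteq[J]$ be a set of $m\ge1$ indices such that $G_j$ is mixing for each $j\in I$, and let $1\le k\le n/(4m)$. For each $j\in I$, let $\mathbf y^j$ be a $k$-tuple of distinct points. Then there are a tuple $\mathbf z\in[n]^k$ and words $w_j$ of length at most $4mkT$ such that
\begin{equation}\label{eq:discordance}
\frac1{mk}\sum_{j\in I}d\big(\mathbf y^j\cdot w_j(G_j),\,\mathbf z\big)\le\frac{24\,mkT}{n}+\frac{6m}{\sqrt n}\,.
\end{equation}
\end{lemma}

\begin{proof}
We construct the words at random and bound the expectation of the left-hand side. The digraph and the switches stay fixed.

\smallskip
\emph{Construction.} Let $V_j$, $j\in I$, be independent lazy words of length $T$, and set $p_{ij}=y^j_i\cdot V_j(G_j)$. Given these points, choose distinct points $q_1,\dots,q_k$ uniformly outside $\{p_{ij}:i\in[k],\,j\in I\}$. We call the points $p_{ij}$ and $q_i$ \emph{markers}. Each marker takes any given value with probability at most $2/n$. For each $j$, the set
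\[
\Lambda_j=\{p_{ij},\,q_i: i\in[k]\}
\]
consists of $2k$ distinct points.

We now build one word $W$, letter by letter. The \emph{position} of a marker is its image under the current prefix of $W$, evaluated in the unswitched digraph $G$. There is one round for each $(i,j)\in[k]\times I$, in a fixed order. Round $(i,j)$ has three parts, and uses fresh randomness:
\begin{enumerate}
\item the \emph{free phase}, a lazy word of length $T$;
\item the \emph{steering phase}, a lazy word of length $T$ conditioned to move the current positions of $(p_{ij},q_i)$ to $(u_j,v_j)$;
\item the \emph{closing letter} $\lb$.
\end{enumerate}
The conditioning in (2) is possible by \eqref{eq:mixing}. Set $w_j=V_jW$ and $z_i=q_i\cdot W(G)$. The length of $w_j$ is at most $T+mk(2T+1)\le4mkT$.

\smallskip
\emph{Discordance requires an accident.} Fix $j\in I$. We say that a marker in $\Lambda_j$ has a \emph{$j$-accident} at a letter of $W$ if three conditions hold: the letter is $\lb$, the marker's position just before it lies in $\{u_j,v_j\}$, and the letter does not close a round of the form $(i',j)$.

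Suppose that neither $p_{ij}$ nor $q_i$ has a $j$-accident. Just before the closing letter of a round $(i',j)$ with $i'\ne i$, the vertices $u_j,v_j$ are occupied by two other markers. So $p_{ij}$ and $q_i$ use the $\lb$-edges out of $\{u_j,v_j\}$ only at the closing letter of round $(i,j)$.

Consider the walk that starts at $p_{ij}$ and reads $W$ in $G_j$. It follows the marker $p_{ij}$ until that closing letter. It then moves from $u_j$ to $v_j\cdot\tau$, which is the new position of $q_i$, and it follows $q_i$ from then on. Hence $y_i^j\cdot w_j(G_j)=z_i$. It follows that $d(\mathbf y^j\cdot w_j(G_j),\mathbf z)$ is at most the total number of $j$-accidents.

\smallskip
\emph{Counting accidents.} The \emph{epoch} of a round consists of its steering phase, its closing letter, and the free phase of the next round if there is one. The first free phase and the epochs partition the letters of $W$.

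The first free phase is independent of the markers, and each prefix acts as a bijection. So before each of its letters, a given marker lies in $\{u_j,v_j\}$ with probability at most $4/n$.

Now consider the epoch of a round $(i',j')$. Condition on the markers and on all letters before this round. Let $x\in\Lambda_j$, and let $\xi$ be the pair of positions of $(p_{i'j'},q_{i'})$ at the end of the free phase of the round.

Suppose first that $x\notin\{p_{i'j'},q_{i'}\}$. By \eqref{eq:mixing} for triples and pairs, given $\xi$, the position of $x$ at the start of the epoch takes each value with probability at most
\[
\frac{1+1/n}{(1-1/n)(n-2)}\le\frac2n\,.
\]
Given $\xi$, the letters of the epoch are independent of this position, and they act as bijections. So at each letter of the epoch, $x$ has a $j$-accident with probability at most $4/n$.

Suppose next that $x\in\{p_{i'j'},q_{i'}\}$, and let $c'\in\{u_{j'},v_{j'}\}$ be its destination. For each $U\in\{\mathsf1,\la,\lb\}^T$, exactly one value of $\xi$ is sent to $(u_{j'},v_{j'})$ by $U(G)$. By \eqref{eq:mixing} for pairs, the steering phase therefore equals $U$ with probability at most
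\[
\frac{1+1/n}{1-1/n}\,3^{-T}\le2\cdot3^{-T}\,.
\]
If $x$ has a $j$-accident at the $t$-th letter of this phase, then the last $T-t$ letters send $c\cdot\tau$ to $c'$ for some $c\in\{u_j,v_j\}$. By \eqref{eq:separated}, the expected number of such accidents is at most
\[
2\sum_{c\in\{u_j,v_j\}}\sum_{t=1}^TP^{T-t}(c\cdot\tau,c')\le2n^{-1/2}\,.
\]
There is no $j$-accident of $x$ at the closing letter: if $j'=j$ it is excluded by definition, and otherwise $c'\notin\{u_j,v_j\}$. In the next free phase $x$ starts from $c'\cdot\tau$, so \eqref{eq:separated} bounds its expected number of $j$-accidents there by $n^{-1/2}$.

The set $\Lambda_j$ has $2k$ elements, the word $W$ has at most $3mkT$ letters, and two points are steered in each of the $mk$ rounds. So the expected number of $j$-accidents is at most
\[
2k\cdot3mkT\cdot\frac4n+2mk\cdot\frac{3}{\sqrt n}=k\Big(\frac{24\,mkT}n+\frac{6m}{\sqrt n}\Big)\,.
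\]
Summing over $j\in I$ shows that \eqref{eq:discordance} holds in expectation, and hence for some outcome.
\end{proof}

We now fix the constants of Theorem \ref{thm:approx}. For $0<\eta\le1$, put
\[
m=m(\eta)=\lceil400\,\eta^{-2}\log n\rceil\,.
\]
Choose $C_0$ so that $8mT\le C_0\eta^{-2}\log^2n$, and let $c_0=1/(240\,C_0)$. For admissible $(k,\eta)$ we then have
\[
8mkT\le C_0\eta^{-2}k\log^2n\le\frac{\eta n}{240}\,,\qquad m\le n^{1/10+o(1)}\,.
\]
In particular $k\le n/(4m)$ and, for large $n$,
\begin{equation}\label{eq:small}
\frac{24\,mkT}{n}+\frac{6m}{\sqrt n}\le\frac{\eta}{40}\,.
\end{equation}

Call a pair $H\in S_n\times S_n$ \emph{$(k,\eta)$-deficient} if it is mixing and there are a set $Y$ of size $k$ and $f\in\Sym(Y)$ with the following property: for every word $w$ of length at most $8mkT$, the permutation $w(H)$ differs from $f$ on at least $\eta k$ points of $Y$.

\begin{proposition}[Few deficient copies]\label{prop:deficient}
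Suppose that $G$ is mixing and the switches are separated. Then, for each admissible $(k,\eta)$, fewer than $m(\eta)$ of the indices $j\in[J]$ are such that $G_j$ is $(k,\eta)$-deficient.
\end{proposition}

\begin{proof}
Suppose that $I$ is a set of $m$ such indices, with witnesses $(Y_j,f_j)$. Let $\mu_j$ be the uniform measure on the orderings of $Y_j$. For $\mathbf z\in[n]^k$, let $A_j(\mathbf z)$ be the set of orderings $\mathbf y$ of $Y_j$ such that
\[
d(\mathbf y\cdot w(G_j),\mathbf z)\le\eta k/4\quad\text{for some word $w$ of length at most $4mkT$.}
\]

We first show that these sets are small. Take $\mathbf y,\mathbf y'\in A_j(\mathbf z)$, with corresponding words $w,w'$, and put $g=w(G_j)\,w'(G_j)^{-1}$. Then $d(\mathbf y\cdot g,\mathbf y')\le\eta k/2$. Since $g$ is given by a word of length at most $8mkT$, deficiency yields $d(\mathbf y\cdot g,\mathbf y\cdot f_j)\ge\eta k$. Hence
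\[
d(\mathbf y\cdot f_j,\mathbf y')\ge\eta k/2\,.
\]
The map $\mathbf y\mapsto\mathbf y\cdot f_j$ preserves $\mu_j$. Applying Lemma \ref{lem:concentration} to $A_j(\mathbf z)$ and its image gives
\begin{equation}\label{eq:theta}
\mu_j(A_j(\mathbf z))\le\theta:=\min\big\{\tfrac12,\ e^{-\eta^2k/128}\big\}\,.
\end{equation}

Now draw $\mathbf y^j$ from $\mu_j$, independently for $j\in I$. Let $\mathcal E_{\mathbf z}$ be the event that $\mathbf y^j\in A_j(\mathbf z)$ for at least $9m/10$ indices $j$. The number of subsets of $I$ of size at most $m/10$ is at most $2^{m/2}$, since the binary entropy of $1/10$ is less than $1/2$. By \eqref{eq:theta} and $2\le1/\theta$,
\[
\bP(\mathcal E_{\mathbf z})\le2^{m/2}\theta^{9m/10}\le\theta^{2m/5}\le e^{-\eta^2km/320}\le n^{-5k/4}\,.
\]
There are $n^k$ tuples $\mathbf z$, so for some choice of the orderings no $\mathcal E_{\mathbf z}$ occurs.

Apply Lemma \ref{lem:coalescence} to this choice. By \eqref{eq:small}, there are $\mathbf z$ and words $w_j$ of length at most $4mkT$ with
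\[
\sum_{j\in I}d(\mathbf y^j\cdot w_j(G_j),\mathbf z)\le\frac{m\eta k}{40}\,.
\]
At most $m/10$ terms of this sum exceed $\eta k/4$. Thus $\mathcal E_{\mathbf z}$ occurs, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $\mathcal B$ be the set of pairs that are $(k,\eta)$-deficient for some admissible $(k,\eta)$. There are $O(\log^2n)$ admissible choices of $(k,\eta)$. By Proposition \ref{prop:deficient} and Lemmas \ref{lem:mixing} and \ref{lem:separated}, w.h.p.\ at most $n^{1/10+o(1)}$ indices $j$ satisfy $G_j\in\mathcal B$. Every $G_j$ has the law of $G$, so
\[
\P(G\in\mathcal B)=\frac1J\,\E\big[|\{j\in[J]:G_j\in\mathcal B\}|\big]\le\frac{n^{1/10+o(1)}}{n^{1/8}}+o(1)=o(1)\,.
\]
Thus w.h.p.\ $G$ is mixing and lies outside $\mathcal B$, which gives the conclusion of the theorem.
\end{proof}

\subsection{Exact words}
For the rest of the paper, fix $\varepsilon\in(0,1/100]$ and set
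\[
\alpha=(\log n)^{-\varepsilon}\,,\qquad s_\star=\max\{s\in\mathbb N:\alpha^s\ge n^{-29/30}\}\,.
\]
Then $s_\star=O(\log n/\log\log n)$, so $C^{s_\star}=n^{o(1)}$ for every constant $C\ge1$. Implicit constants may now depend on $\varepsilon$. We first find one element of small support.

\begin{lemma}\label{lem:seed}
With high probability there is $g_1\in\langle\sigma,\tau\rangle$ such that
\[
|g_1|=O(\alpha^{-2}n)\,,\qquad \alpha n/2\le|\supp g_1|\le2\alpha n\,.
\]
\end{lemma}

\begin{proof}
Let $F$ be the indicator that a permutation has a cycle whose length lies in $R=[(1-2\alpha)n,(1-\alpha)n]$. There is at most one such cycle, so the mean of $F$ is $p=\sum_{\ell\in R\cap\mathbb N}1/\ell\ge\alpha/2$. Put $M=\lceil\alpha^{-2}\rceil$ and $N=\sum_{i=1}^MF(\sigma\tau^i)$. Each $\sigma\tau^i$ is uniform, so $\E[N]=Mp\to\infty$.

Expand $F=\sum_\chi c_\chi\chi$ in irreducible characters. The coefficients are real and $\sum_\chi c_\chi^2=p\le1$. The trivial character has coefficient $p$. The sign character has coefficient $0$, because given the long cycle, the remaining points are permuted uniformly and there are at least two of them. For $i<j$, the pair $(\sigma\tau^i,\tau)$ is uniform. The orthogonality relations then give
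\[
\E\big[F(\sigma\tau^i)F(\sigma\tau^j)\big]=\sum_\chi c_\chi^2\,\E\Big[\frac{\chi(\tau^{j-i})}{\chi(1)}\Big]\,.
\]
The expected number of fixed points of $\tau^{j-i}$ is the number of divisors of $j-i$, which is at most $M$. By Markov's inequality and \eqref{eq:ratio}, the last display is at most
\[
p^2+n^{-1/3}+\frac M{\log^2n}=(1+o(1))\,p^2\,.
\]
Hence $\Var(N)=o(\E[N]^2)$, and w.h.p.\ some $\sigma\tau^i$ with $i\le M$ has a cycle of length $\ell\in R$.

Take $g_1=(\sigma\tau^i)^\ell$. It has length at most $(M+1)n$ and moves at most $n-\ell\le2\alpha n$ points. For the lower bound, fix $i$ and condition on the long cycle. The expected number of other points whose cycle length divides $\ell$ is at most the number of divisors of $\ell$, hence at most $2\sqrt n$. By Markov's inequality and a union bound over $i\le M$, w.h.p.\ there are at most $\alpha n/2$ such points. All other points outside the long cycle are moved by $g_1$.
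\end{proof}

\begin{lemma}\label{lem:commutator}
Suppose that $G$ is mixing. Let $g,h\in\langle\sigma,\tau\rangle$ have supports of sizes $\beta n$ and $\gamma n$, where $\gamma\le1/100$ and $\beta\gamma n\ge n^{1/100}$. Then there is $g'\in\langle\sigma,\tau\rangle$ such that
\[
|g'|\le2|g|+2|h|+4T\,,\qquad \beta\gamma n/2\le|\supp g'|\le4\beta\gamma n\,.
\]
\end{lemma}

\begin{proof}
Let $U$ be a lazy word of length $T$, and set $\tilde h=U(G)\,h\,U(G)^{-1}$. Then $x\in\supp\tilde h$ if and only if $x\cdot U(G)\in\supp h$. Define
\[
\Delta=\supp g\cap\supp\tilde h\,,\qquad\Delta'=\{x\in\Delta:x\cdot g\in\supp\tilde h\}\,.
\]
By \eqref{eq:mixing} for points and pairs,
\[
\bE|\Delta|=(1+o(1))\beta\gamma n\,,\quad
\bE\big[|\Delta|(|\Delta|-1)\big]\le(1+o(1))(\beta\gamma n)^2\,,\quad
\bE|\Delta'|\le2\beta\gamma^2n\,.
\]
By the inequalities of Chebyshev and Markov, we can fix $U$ so that $|\Delta|/(\beta\gamma n)\in[0.9,1.1]$ and $|\Delta'|\le0.4\,\beta\gamma n$.

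Let $g'=g\tilde hg^{-1}\tilde h^{-1}$. It has the required length, and it moves $x$ exactly when $x\cdot g\tilde h\ne x\cdot\tilde hg$. If $x\in\Delta\setminus\Delta'$, then $x\cdot g\tilde h=x\cdot g\ne x\cdot\tilde hg$. If none of $x$, $x\cdot g$ and $x\cdot\tilde h$ lies in $\Delta$, then $x\cdot g\tilde h=x\cdot\tilde hg$. Hence $|\Delta|-|\Delta'|\le|\supp g'|\le3|\Delta|$.
\end{proof}

\begin{proposition}[Supports at all scales]\label{prop:ladder}
With high probability there are elements $g_s\in\langle\sigma,\tau\rangle$, $1\le s\le s_\star$, such that, uniformly in $s$,
\begin{equation}\label{eq:ladder}
|g_s|=O(s^2\alpha^{-2}n)\,,\qquad 2\Big(\frac\alpha4\Big)^s\le\frac{|\supp g_s|}{n}\le\frac{(8\alpha)^s}4\,.
\end{equation}
\end{proposition}

\begin{proof}
Assume that $G$ is mixing, and take $g_1$ from Lemma \ref{lem:seed}. For $s\ge2$, obtain $g_s$ by applying Lemma \ref{lem:commutator} to $g_{\lfloor s/2\rfloor}$ and $g_{\lceil s/2\rceil}$. The bounds on the support follow by induction. The hypotheses of the lemma hold because $\alpha\to0$ and $(\alpha/4)^sn\ge n^{1/30-o(1)}$.

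Let $L_r$ be the maximum of $|g_s|$ over $s\le\min\{2^r,s_\star\}$. Then $L_{r+1}+2T\le4(L_r+2T)$, which gives $|g_s|\le4s^2(|g_1|+2T)$.
\end{proof}

The next lemma is the step that we iterate.

\begin{lemma}\label{lem:step}
Suppose that $G$ satisfies the conclusion of Theorem \ref{thm:approx}. Let $g\in\langle\sigma,\tau\rangle$ have support of size $k\ge12$, let $K$ be the power of two in $[2k,4k)$, and let $(K,\eta)$ be admissible. Then, for every $f\in A_n$ and every real $S\ge\max\{k,|\supp f|\}$, there is an even $h\in\langle\sigma,\tau\rangle$ such that
\[
|h|\le\frac{16S}{k}\,(|g|+2n)\,,\qquad|\supp(fh^{-1})|\le256\,\eta S\,.
\]
\end{lemma}

\begin{proof}
We first write $f$ exactly as a product of $S_n$-conjugates of $g^{\pm1}$. Taking alternate points along each cycle of $g$ gives a set $Z$ with $|Z|\ge k/3$ and $Z\cap(Z\cdot g)=\emptyset$. Call a product of $2r$ disjoint transpositions a \emph{block} if $r\le\lfloor|Z|/2\rfloor$. If $\iota$ is a product of $r$ disjoint transpositions inside $Z$, then
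\[
\iota\,(g^{-1}\iota g)=(\iota g^{-1}\iota)\,g
\]
is a product of $2r$ disjoint transpositions. So every block is the product of a conjugate of $g^{-1}$ and a conjugate of $g$.

Every cycle is a product of two involutions on its support. Hence $f=\iota_1\iota_2$, where $\iota_1$ and $\iota_2$ each consist of at most $S/2$ disjoint transpositions. They have the same parity. If both are odd, split off one transposition from each, writing $\iota_1=\iota_1't_1$ and $\iota_2=t_2\iota_2'$. For a transposition $t$ disjoint from $t_1$ and $t_2$, we have $t_1t_2=(t_1t)(tt_2)$, which is a product of two blocks.

A largest block has $2\lfloor|Z|/2\rfloor\ge k/4$ transpositions. So an even involution with at most $S/2$ transpositions is a product of at most $\lceil2S/k\rceil\le3S/k$ blocks. In all, $f$ is a product of at most $6S/k+2\le8S/k$ blocks. It is therefore a product of an even number, at most $16S/k$, of conjugates $\pi^{-1}g^{\pm1}\pi$ with $\pi\in S_n$.

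We now approximate one such conjugate. Choose a set $Y$ of size $K$ containing both $\supp g$ and $(\supp g)\cdot\pi$, and extend the restriction of $\pi$ to $\supp g$ to a permutation of $Y$. Theorem \ref{thm:approx} gives $\tilde\pi\in\langle\sigma,\tau\rangle$ with $|\tilde\pi|\le n$ that agrees with $\pi$ on $\supp g$ outside a set $E$ of size less than $\eta K<4\eta k$.

If $x\in\supp g$ and neither $x$ nor $x\cdot g$ lies in $E$, then $\pi^{-1}g\pi$ and $\tilde\pi^{-1}g\tilde\pi$ both send $x\cdot\pi$ to $x\cdot g\pi$. So these two permutations, each with support of size $k$, agree on at least $k-2|E|$ points that they both move. It follows that
\[
d(\pi^{-1}g\pi,\tilde\pi^{-1}g\tilde\pi)\le4|E|\le16\eta k\,,
\]
and the same holds for their inverses. Let $h$ be obtained from the product for $f$ by replacing every $\pi$ with its $\tilde\pi$. Then $h$ is even, it has the required length, and $d(f,h)\le256\eta S$ by \eqref{eq:errors}.
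\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume the conclusions of Theorem \ref{thm:approx} and Proposition \ref{prop:ladder}. We show that every $f\in A_n$ is given by a word of length $O(n(\log n)^{2+15\varepsilon})$. This suffices: $\varepsilon$ is arbitrarily small, and if a generator is odd, one more letter reaches every odd permutation.

\smallskip
\emph{Choice of parameters.} Set $s_0=\lceil2/\varepsilon\rceil+12$. The function
\[
s\longmapsto\frac{s-2/\varepsilon}{3}-\varepsilon s-1
\]
is affine and increasing, and equals $1-12\varepsilon>0$ at $s=2/\varepsilon+12$. So there is $\delta=\delta(\varepsilon)>0$ such that
\begin{equation}\label{eq:exponents}
\frac{s-2/\varepsilon}3\ge\varepsilon s+1+\delta s\qquad\text{for all }s\ge s_0\,.
\end{equation}
For $s_0\le s\le s_\star$, let $k_s=|\supp g_s|$, and let $K_s$ be the power of two in $[2k_s,4k_s)$. Since $\log^2n=\alpha^{-2/\varepsilon}$, the bounds \eqref{eq:ladder} give
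\[
\frac{K_s\log^2n}{n}\le8^s\alpha^{s-2/\varepsilon}\,,
\]
which tends to $0$ uniformly in $s$ by \eqref{eq:exponents}. So there is a smallest $\eta_s$ for which $(K_s,\eta_s)$ is admissible, and
\begin{equation}\label{eq:eta}
\eta_s\le2\max\big\{n^{-1/20},\ c_0^{-1/3}\,2^s\alpha^{(s-2/\varepsilon)/3}\big\}\,.
\end{equation}

For $s_0\le s<s_\star$, put $s^+=\min\{\lceil(1+\varepsilon)s\rceil,s_\star\}$. Then $s^+\le2s$ and $s^+-s\le\varepsilon s+1$, so by \eqref{eq:ladder},
\[
\frac{k_{s^+}}{k_s}\ge128^{-s}\alpha^{\varepsilon s+1}\ge n^{-\varepsilon-o(1)}\,.
\]
The first term in the maximum in \eqref{eq:eta} is $o(k_{s^+}/k_s)$ because $\varepsilon\le1/100$. By \eqref{eq:exponents}, the second term is at most $c_0^{-1/3}(256\,\alpha^\delta)^s\,k_{s^+}/k_s$, which is also $o(k_{s^+}/k_s)$. Both estimates are uniform in $s$. At the last scale, $k_{s_\star}=n^{1/30+o(1)}$ and $\eta_{s_\star}\le2n^{-1/20}$. For large $n$ we conclude that
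\begin{equation}\label{eq:descent}
256\,\eta_{s_0}\le\tfrac12\,,\qquad
256\,\eta_sk_s\le k_{s^+}\quad(s_0\le s<s_\star)\,,\qquad
256\,\eta_{s_\star}k_{s_\star}<1\,.
\end{equation}

We now apply Lemma \ref{lem:step} repeatedly, each time replacing the current even permutation $f$ by the even remainder $fh^{-1}$.

\smallskip
\emph{Large supports.} Use $g=g_{s_0}$ and $\eta=\eta_{s_0}$, with $S=n,n/2,n/4,\dots$ for as long as $S>k_{s_0}$. By \eqref{eq:descent}, each step leaves a remainder with support of size at most $S/2$. At the end, the support has size at most $k_{s_0}$. The elements $h$ used in these steps have total length at most
\[
\frac{32n}{k_{s_0}}\,(|g_{s_0}|+2n)=O(\alpha^{-s_0-2}n)=O\big(n(\log n)^{2+15\varepsilon}\big)\,.
\]

\smallskip
\emph{Intermediate and small supports.} Start with $s=s_0$. When the support has size at most $k_s$, use $g=g_s$, $\eta=\eta_s$ and $S=k_s$. If $s<s_\star$, then by \eqref{eq:descent} the new support has size at most $k_{s^+}$, and we continue with $s^+$. If $s=s_\star$, the new support has size less than $1$, so the remainder is the identity.

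The values of $s$ grow by a factor of at least $1+\varepsilon$ at each step except possibly the last. So the sum of their squares is $O(s_\star^2)$. By \eqref{eq:ladder}, the elements $h$ used in these steps have total length
\[
O(s_\star^2\,\alpha^{-2}n)=O\big(n(\log n)^{2+2\varepsilon}\big)\,.
\]
The original permutation $f$ is the product, in reverse order, of all the elements $h$ that were used. This proves the theorem.
\end{proof}

\end{document}
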